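\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{de}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\ab}{\overline{a}}
\newcommand{\dv}{\operatorname{div}}

\title[Elliptic equations periodic in the unknown]{Homogenization of quasilinear elliptic equations\\ with coefficients periodic in the unknown}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We homogenize the equation $-\dv(A(x/\ep,u/\ep)\nabla u)=f$, and its versions with a flux monotone in the gradient, in every dimension. The coefficients are periodic in both variables, measurable in the first and Osgood continuous in the second. The Osgood condition cannot be weakened. The effective flux is a maximal monotone graph, given by a cell problem with one additional variable. It is single-valued outside $\Q^N$ and, for a generic smooth scalar coefficient, multivalued at every nonzero rational slope.
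\end{abstract}

\maketitle

\section{Introduction}

We study the limit as $\ep\to0$ of equations whose model is
\begin{equation}\label{model}
-\dv\left(A\left(\frac x\ep,\frac{u^\ep}\ep\right)\nabla u^\ep\right)=f\quad\text{in }\Omega\subset\R^N,
\end{equation}
where $A(y,s)$ is uniformly elliptic and periodic in $y$ and $s$. The graph of $u^\ep$ thus lies in a medium of period $\ep$ in all $N+1$ directions. The difficulty of such a problem depends on how the unknown enters the coefficient:
\begin{itemize}
\item for $A(x/\ep)$, the limit flux is linear;
\item for $A(x/\ep,u)$, the unknown is frozen in a linear cell problem, and the limit flux is $\overline A(u)\nabla u$;
\item for $A(x/\ep,u/\ep)$, a corrector of size $\ep$ changes the coefficient by an amount of order one, and nothing can be frozen.
\end{itemize}
The third case dates from the early years of homogenization theory, see \cite{blp,bm}. To our knowledge it has remained open for $N\geq2$, apart from coefficients with a special structure.

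Our aim is to \emph{solve it in every dimension, with no structural assumption and no regularity in $y$}. We use the additional variable and the twisted test functions with which Monneau and Patrizi \cite{mp}, following Imbert and Monneau \cite{im}, homogenized the Peierls--Nabarro model. We carry this idea from viscosity solutions over to weak solutions.

\subsection{Setting of the problem}
More generally, for $N\ge1$ we consider
\begin{equation}\label{uep}
\begin{cases}
-\dv a\left(\frac x\ep,\frac{u^\ep}\ep,\nabla u^\ep\right)=f&\text{in }\Omega,\\
u^\ep-g\in H^1_0(\Omega),
\end{cases}
\end{equation}
where $a:\R^N\times\R\times\R^N\to\R^N$ is a Borel function. For some $\lam,M>0$ we assume:
\begin{itemize}
\item[(H1)] $a(y,s,\xi)$ is $\Z^{N+1}$-periodic in $(y,s)$, and $|a(y,s,0)|\le M$;
\item[(H2)] $(a(y,s,\xi)-a(y,s,\xi'))\cdot(\xi-\xi')\ge\lam|\xi-\xi'|^2$, and $a$ is $M$-Lipschitz in $\xi$;
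\item[(H3)] $|a(y,s,\xi)-a(y,s',\xi)|\le\omega(|s-s'|)(1+|\xi|)$, where $\omega$ is continuous, nondecreasing, vanishes exactly at $0$, and
$$\int_0^1\frac{dt}{\omega(t)}=+\infty;$$
\item[(H4)] $\Omega$ is open and bounded, $f\in H^{-1}(\Omega)$ and $g\in H^1(\Omega)$.
\end{itemize}
This covers \eqref{model} for every bounded, uniformly elliptic, periodic matrix that is Lipschitz in $s$, symmetric or not.

The homogenized problem is
\begin{equation}\label{ueff}
\begin{cases}
-\dv\sigma=f,\quad \sigma\in\ab(\nabla u)&\text{in }\Omega,\\
u-g\in H^1_0(\Omega),
\end{cases}
\end{equation}
for a set-valued map $\ab$, the \emph{effective flux}. We call $u$ a solution if some $\sigma\in L^2(\Omega)^N$ satisfies \eqref{ueff}, the inclusion holding almost everywhere.

\subsection{Main results}
The cell problem is posed on the torus $\T=\R^{N+1}/\Z^{N+1}$, with variables $(y,\theta)$. For $p\in\R^N$ set
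$$D_p=\nabla_y+p\,\p_\theta,\qquad \mathcal H_p=\{V\in L^2(\T):D_pV\in L^2(\T)^N\}.$$
A \emph{corrector of slope $p$} is a distributional solution $V\in\mathcal H_p$ of
\begin{equation}\label{cell}
-D_p\cdot a(y,\theta+V,p+D_pV)=0\quad\text{in }\T.
\end{equation}
We define
\begin{equation}\label{abar}
\ab(p)=\left\{\int_\T a(y,\theta+V,p+D_pV)\,:\ V\text{ is a corrector of slope }p\right\}.
\end{equation}
An \emph{entire solution} is a function $W\in H^1_{loc}(\R^N)$ with $\dv a(y,W,\nabla W)=0$.

\begin{thm}[Effective flux]\label{thmcell}
Assume (H1)--(H3).
\begin{itemize}
\item[(i)] Each $\ab(p)$ is nonempty, compact and convex, and $\ab$ is maximal monotone.
\item[(ii)] If $J\in\ab(p)$, $K\in\ab(q)$ and $p\ne q$, then $(K-J)\cdot(q-p)>0$. If $\omega(t)=Lt$, then, with $C=C(\lam,M)$,
\begin{equation}\label{modulus}
(K-J)\cdot(q-p)\ge\frac\lam4|q-p|^2\exp\left(-\frac{CL(1+|p|)}{|q-p|}\right).
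\end{equation}
\item[(iii)] If $p\notin\Q^N$, there is exactly one corrector $V_p$ of slope $p$ with zero mean. It satisfies $\p_\theta V_p\ge-1$ in the sense of distributions, and $\ab(p)$ is a single point.
\item[(iv)] If $np\in\Z^N$ for an integer $n\ge1$, then $\ab(p)$ is the convex hull of the mean values of $a(y,W,\nabla W)$, where $W$ ranges over the entire solutions such that $W-p\cdot y$ is $n\Z^N$-periodic.
\end{itemize}
\end{thm}

\begin{thm}[Convergence]\label{thmconv}
Assume (H1)--(H4). Problem \eqref{ueff} has a unique solution $u^0$, and any solutions $u^\ep$ of \eqref{uep} converge to $u^0$ weakly in $H^1(\Omega)$ as $\ep\to0$. Every weak limit point $\sigma$ in $L^2$ of $a(x/\ep,u^\ep/\ep,\nabla u^\ep)$ satisfies \eqref{ueff} with $u=u^0$.
\end{thm}

Where the limit gradient is not rational, the corrector also describes the oscillations of $u^\ep$.

\begin{thm}[Two-scale limit]\label{thmtwo}
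Assume (H1)--(H4) and let $\Omega_*=\{x\in\Omega:\nabla u^0(x)\notin\Q^N\}$. If $\Phi(y,s,\xi)$ is bounded, continuous and periodic in $(y,s)$, then
$$\Phi\left(\frac x\ep,\frac{u^\ep}\ep,\nabla u^\ep\right)\rightharpoonup\int_\T\Phi(y,\theta+V_p,p+D_pV_p)\,\Big|_{p=\nabla u^0(x)}$$
weakly-$*$ in $L^\infty(\Omega_*)$.
\end{thm}

On $\Omega\setminus\Omega_*$ we do not claim that the limit flux is independent of the subsequence. Section \ref{secex} shows that multivalued effective fluxes are typical, and that (H3) is optimal.

\subsection{Brief review of the literature}
The linear theory can be found in Bensoussan, Lions and Papanicolaou \cite{blp} and in Murat and Tartar \cite{mt}. Quasilinear equations were considered by Boccardo and Murat \cite{bm}, the earlier work closest to our problem. Fluxes $a(x/\ep,u,\nabla u)$ were treated by Fusco and Moscariello \cite{fm}. Some cases of \eqref{model} reduce to known results. If $A(y,s)=\alpha(s)B(y)$, the Kirchhoff transformation makes the equation linear. If $N=1$, one integration gives an ordinary differential equation of the type studied by Piccinini \cite{pi}.

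Integral functionals periodic in $(x/\ep,u/\ep)$ were homogenized by E \cite{e}. Their plane-like minimizers are the subject of the theory of Moser \cite{mo}, and the differentiability of the effective energy was analysed by Senn \cite{se}. These results concern minimizers and do not apply to \eqref{model}, which in general is not an Euler--Lagrange equation.

For viscosity solutions, periodicity in $u/\ep$ was treated by Imbert and Monneau \cite{im} and by Barles \cite{ba} for first order equations, and in \cite{imr,mp} for non-local ones. Cesaroni, Dirr and Novaga \cite{cdn} found an effective operator discontinuous at $p=0$ for a semilinear heat equation.

Besides the idea taken from \cite{im,mp}, we borrow three tools. The first is the method of oscillating test functions \cite{mt}, combined with Minty's monotonicity argument. The second is the elliptic regularization in $\theta$, which Moser \cite{mo} used in the variational setting. The third is the singular weight used to prove uniqueness for quasilinear equations, as in Artola \cite{ar} and Carrillo and Chipot \cite{cc}. The new step is to make this weight periodic, which turns it into a twisted test function.

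\subsection{Organization of the paper}
Section \ref{secex} contains examples, and Section \ref{secstrat} outlines the proofs. Preliminary facts are collected in Section \ref{secprel}. In Section \ref{secconv} we prove Theorem \ref{thmconv}, taking Theorem \ref{thmcell} for granted. The correctors are built in Section \ref{seccor}, where Theorem \ref{thmcell} is proved. Theorem \ref{thmtwo} is proved in Section \ref{sectwo}, and Proposition \ref{generic} in the Appendix.

\subsection{Notations}
We write $Q=(0,1)^N$ and $d(t)=\operatorname{dist}(t,\Z)$. Open balls are denoted by $B_r(x)$, and $B_r=B_r(0)$. The action of $f\in H^{-1}$ on $\psi\in H^1_0$ is $f[\psi]$. The \emph{flux} of a function $v^\ep$ is $a(x/\ep,v^\ep/\ep,\nabla v^\ep)$. The \emph{mean flux} of a corrector is the integral in \eqref{abar}.

\section{Examples and interpretation of the homogenization results}\label{secex}

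\subsection{Locking at rational slopes}
For $N=1$, the entire solutions of \eqref{model} with flux $J$ solve $W'=J/A(y,W)$. Their mean slope is a rotation number, which may keep a rational value on a whole interval of values of $J$. This mode locking persists in higher dimensions.

Let $p=k/n\ne0$ with $k\in\Z^N$, and take $A(y,s)=B(ns-k\cdot y)$, where $B$ is a smooth, $1$-periodic, symmetric positive definite matrix. Each function $p\cdot y+c$ is an entire solution, with flux $B(nc)p$. By Theorem \ref{thmcell}(iv), $\ab(p)$ contains the convex hull of the curve $t\mapsto B(t)p$. We can choose $B$ so that this hull contains a ball $B_\rho(J_0)$.

Now let $g=p\cdot x$ and $f=\dv F$ with $\|F\|_\infty<\rho$. Then $u=p\cdot x$ and $\sigma=J_0-F$ solve \eqref{ueff}. Hence $u^\ep\rightharpoonup p\cdot x$ for all these loads $f$, and no single-valued flux can describe the limit. Generically, all nonzero rational slopes are points of discontinuity at once.

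\begin{prop}[Generic jumps]\label{generic}
Let $a(y,s,\xi)=A(y,s)\xi$ with $A$ scalar. For $A$ in a dense $G_\delta$ subset of the positive functions of $C^\infty(\T)$, the set $\ab(p)$ has more than one point if and only if $p\in\Q^N\setminus\{0\}$.
\end{prop}

\subsection{Optimality of the Osgood condition}
Let $\omega$ be a concave modulus with $\int_0^1dt/\omega(t)<\infty$. Set $b(t)=\omega(d(t))$ and $T=\int_0^1dt/b(t)<\infty$. Take $\Omega=(0,1)$, $f=0$ and
$$A(y,s)=\frac1{1+b(s-y)},\qquad g(x)=\left(1+\frac1{2T}\right)x.$$
All our assumptions hold, except the divergence of the integral in (H3).

If $w'=b(w/\ep)$, then $x+w(x)$ has flux $1$. Such a function $w$ can rest at any multiple of $\ep$, and it can pass from one multiple to the next on an interval of length $\ep T$. Climbing from $0$ to $1/(2T)$ therefore takes a length $1/2+O(\ep)$. The remaining length can be spent at the first multiple of $\ep$ or at the last one. This gives two families of solutions of \eqref{uep}, with the distinct limits
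$$x+\frac{(x-1/2)^+}{T}\qquad\text{and}\qquad x+\frac{\min(x,1/2)}{T}.$$

\section{Strategies of the main proofs}\label{secstrat}

\subsection{Strategy for the proof of convergence}
Inserting the ansatz
$$u^\ep(x)\simeq u^0(x)+\ep V\left(\frac x\ep,\frac{u^0(x)}\ep\right)$$
in \eqref{uep} leads formally to \eqref{cell}. A corrector provides exact solutions $v^\ep(\cdot,\theta)$ of the equation with $f=0$. They are close to $p\cdot x$ and are indexed by the additional variable $\theta$.

The classical method tests the difference of the two equations with $u^\ep-v^\ep$. This fails here, because the fluxes are evaluated at the different heights $u^\ep/\ep$ and $v^\ep/\ep$. The resulting error is of order one, except where
$$w^\ep=\frac{u^\ep-v^\ep}{\ep}$$
is close to an integer. We therefore test with $\ep G(w^\ep)$, where $G'\ge0$ is periodic, has mean one and is concentrated near $\Z$. With $F=u^\ep-p\cdot x$, this function has the form
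$$F+\ep\,\Gamma\left(\frac x\ep,\frac F\ep\right),\qquad\Gamma\text{ periodic in its last variable},$$
of the twisted test function in \cite{mp}. It has the same limit as $u^\ep-v^\ep$, but its gradient is concentrated where the two fluxes can be compared.

A staircase $G$ would produce no error, but it is not an admissible test function. As in \cite{mp}, we use a Lipschitz approximation in the last variable and accept a small error. The Osgood condition leaves a positive term, which gives strict monotonicity.

\subsection{Strategy for the construction of correctors}
Equation \eqref{cell} controls only $N$ of the $N+1$ derivatives of $V$. We proceed in two steps.

\noindent{\bf Step 1: Regularization.} We add $-\nu\p^2_\theta V$ to \eqref{cell}. The solutions of the new problem are totally ordered. Comparing one of them with its translates gives $\p_\theta V\ge-1$, and this yields compactness uniformly in $\nu$.

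\noindent{\bf Step 2: Maximality.} For $\nu>0$ the mean flux is a continuous function $J^\nu(p)$. We solve $p+J^\nu(p)=b$ by Brouwer's theorem, and only then let $\nu\to0$. In this way the jumps of the limit graph are filled by correctors.

\section{Results about weak solutions}\label{secprel}

\subsection{Existence}
By (H1) and (H2),
\begin{equation}\label{growth}
a(y,s,\xi)\cdot\xi\ge\lam|\xi|^2-M|\xi|,\qquad|a(y,s,\xi)|\le M(1+|\xi|).
\end{equation}

\begin{prop}[Existence for \eqref{uep}]\label{exist}
Problem \eqref{uep} has a solution. All solutions are bounded in $H^1(\Omega)$, uniformly in $\ep$.
\end{prop}

\begin{proof}
For $w\in L^2(\Omega)$, replace $u^\ep/\ep$ by $w/\ep$ in \eqref{uep}. By (H2) and the Browder--Minty theorem, the new problem has a unique solution $u$. Testing with $u-g$ and using \eqref{growth} bounds $u-g$ in $H^1_0$, independently of $w$ and $\ep$. The map $w\mapsto u$ is continuous in $L^2$ by (H2), (H3) and dominated convergence. Schauder's theorem gives a fixed point.
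\end{proof}

\subsection{Twisting profiles}
For $\eta>0$ define
$$\gamma_\eta(t)=\frac1{\eta+\omega(d(t))},\qquad G_\eta(t)=\int_0^t\gamma_\eta^2,\qquad H_\eta(t)=\int_0^t\gamma_\eta,$$
and let $\kappa_\eta=G_\eta(1)$ and $\ell_\eta=H_\eta(1)$. Since $\gamma_\eta$ is positive and periodic,
\begin{equation}\label{affine}
|G_\eta(t)-\kappa_\eta t|\le\kappa_\eta,\qquad|H_\eta(t)-\ell_\eta t|\le\ell_\eta.
\end{equation}
By Jensen's inequality and (H3),
\begin{equation}\label{infty}
\kappa_\eta\ge\ell_\eta^2\to+\infty\quad\text{as }\eta\to0.
\end{equation}
For $0<t<1$ we have $|H_\eta(t)-\ell_\eta/2|\le1/\omega(d(t))$. Hence, for every $t\in\R$,
\begin{equation}\label{stair}
\frac{H_\eta(t)}{\ell_\eta}\to S(t):=\frac{\lfloor t\rfloor+\lceil t\rceil}2\quad\text{as }\eta\to0.
\end{equation}

\begin{lem}[Weighted monotonicity]\label{point}
With $\gamma=\gamma_\eta(s-s')$, we have
$$\gamma^2\big(a(y,s,\xi)-a(y,s',\xi')\big)\cdot(\xi-\xi')\ge\frac\lam2\gamma^2|\xi-\xi'|^2-\frac1{2\lam}(1+|\xi'|)^2.$$
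\end{lem}

\begin{proof}
By periodicity and (H3), $\gamma|a(y,s,\xi')-a(y,s',\xi')|\le1+|\xi'|$. By (H2), the left side is therefore at least $\lam\gamma^2|\xi-\xi'|^2-\gamma|\xi-\xi'|(1+|\xi'|)$. We conclude with Young's inequality.
\end{proof}

\subsection{The solutions associated with a corrector}
Trigonometric polynomials are dense in $\mathcal H_p$, so every element of $\mathcal H_p$ is a test function for \eqref{cell}. Let $V$ be a corrector of slope $p$ and mean flux $J$. Write $\xi=p+D_pV$ and $\tau=a(y,\theta+V,\xi)$. Testing with $V$ and using \eqref{growth}, we get
\begin{equation}\label{energy}
\int_\T\tau\cdot\xi=J\cdot p,\qquad\frac1{2\lam}\int_\T(1+|\xi|)^2\le C_1(1+|p|)^2,
\end{equation}
with $C_1=C_1(\lam,M)$. Define
\begin{equation}\label{leaf}
U_\theta(y)=p\cdot y+\theta+V(y,p\cdot y+\theta).
\end{equation}
The shear $(y,\theta)\mapsto(y,p\cdot y+\theta)$ turns $D_p$ into $\nabla_y$. Thus the usual chain rule holds in $\mathcal H_p$, and $U_\theta$ is an entire solution for almost every $\theta$. Moreover,
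\begin{equation}\label{equiv}
U_\theta(y+k)+m=U_{\theta+p\cdot k+m}(y)\quad\text{for }k\in\Z^N,\ m\in\Z.
\end{equation}

\begin{de}[Admissible family]
A family $u^\ep(x,\theta)$, bounded in $L^2((0,1);H^1(\Omega))$ and with flux $\sigma^\ep$, is admissible with source $f\in H^{-1}(\Omega)$ and limit $(u,\sigma)$ if:
\begin{itemize}
\item $-\dv\sigma^\ep(\cdot,\theta)=f$ in $\Omega$ for almost every $\theta$;
\item $u^\ep\to u$ in $L^2(\Omega\times(0,1))$, where $u$ does not depend on $\theta$;
\item $\int_0^1\sigma^\ep\,d\theta\rightharpoonup\sigma$ weakly in $L^2(\Omega)^N$.
\end{itemize}
\end{de}

Here $\ep$ may run along a sequence, and $u^\ep$ may be independent of $\theta$. The definition implies $u\in H^1(\Omega)$ and $-\dv\sigma=f$.

\begin{lem}[Rescaled correctors]\label{resc}
The family $v^\ep(x,\theta)=\ep U_\theta(x/\ep)$ is admissible, with source $0$ and limit $(p\cdot x,J)$. In addition, $\int_0^1(1+|\nabla v^\ep|)^2d\theta\to\int_\T(1+|\xi|)^2$ in the sense of distributions.
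\end{lem}

\begin{proof}
For $h\in L^1(\T)$ we have
$$\int_0^1h\left(\frac x\ep,\frac{p\cdot x}\ep+\theta\right)d\theta=\int_0^1h\left(\frac x\ep,\theta\right)d\theta.$$
This is a periodic function of $x/\ep$. It converges to $\int_\T h$ weakly in $L^1(\Omega)$, and weakly in $L^2(\Omega)$ if $h\in L^2(\T)$. We apply this to $V^2$, $(1+|\xi|)^2$ and $\tau$.
\end{proof}

\section{The proof of convergence}\label{secconv}

The following lemma is the core of the paper. Its proof, in Subsection \ref{prooflem}, uses only Section \ref{secprel}.

\begin{lem}[Twisted monotonicity]\label{twist}
Let $u^\ep(x,\theta')$ be admissible, with limit $(u,\sigma)$. Let $v^\ep(x,\theta)$ be associated with a corrector of slope $p$ and mean flux $J$. Set $w^\ep=(u^\ep-v^\ep)/\ep$, and denote by $\langle\cdot\rangle$ the mean over $(\theta,\theta')\in(0,1)^2$. Then, for $\eta>0$ and $0\le\varphi\in C_c^\infty(\Omega)$,
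\begin{equation}\label{main}
\begin{split}
\frac\lam2\ell_\eta^2\int\varphi|\nabla u-p|^2
&\le\frac\lam2\limsup_{\ep\to0}\int\varphi\,\big\langle|\nabla(\ep H_\eta(w^\ep))|^2\big\rangle\\
&\le\kappa_\eta\int\varphi\,(\sigma-J)\cdot(\nabla u-p)+C_1(1+|p|)^2\int\varphi.
\end{split}
\end{equation}
\end{lem}

\subsection{Proof of Theorem \ref{thmconv}}\label{proofconv}\mbox{}

\noindent{\bf Step 1: Compactness.}
By Proposition \ref{exist}, every sequence $\ep\to0$ has a subsequence along which $u^\ep\to u$ weakly in $H^1$ and strongly in $L^2$, and the fluxes converge weakly in $L^2$ to some $\sigma$. This subsequence is admissible, and $u-g\in H^1_0(\Omega)$.

\noindent{\bf Step 2: The limit of any admissible family satisfies $\sigma\in\ab(\nabla u)$.}
Let $J\in\ab(p)$. We divide \eqref{main} by $\kappa_\eta$ and let $\eta\to0$. By \eqref{infty},
$$(\sigma(x)-J)\cdot(\nabla u(x)-p)\ge0\quad\text{for almost every }x.$$
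Outside a single null set, this holds for all $(p,J)$ in a countable dense subset of the graph of $\ab$, and hence on the whole graph. Maximality, from Theorem \ref{thmcell}(i), gives $\sigma(x)\in\ab(\nabla u(x))$. In particular, the limit found in Step 1 solves \eqref{ueff}.

\noindent{\bf Step 3: Uniqueness and conclusion.}
If $(u,\sigma)$ and $(u',\sigma')$ solve \eqref{ueff}, then
$$\int_\Omega(\sigma-\sigma')\cdot(\nabla u-\nabla u')=0.$$
By Theorem \ref{thmcell}(ii), $\nabla u=\nabla u'$ almost everywhere, so $u=u'$. The whole family $u^\ep$ therefore converges.\qed

\subsection{Proof of Lemma \ref{twist}}\label{prooflem}
Fix $\eta$ and put $w=u-p\cdot x$. Let $\sigma^\ep$ and $\tau^\ep$ be the fluxes of $u^\ep$ and $v^\ep$, and let $f$ be the source of $u^\ep$. Define
$$z^\ep=\ep G_\eta(w^\ep),\qquad h^\ep=\ep H_\eta(w^\ep).$$
By \eqref{affine}, $z^\ep\to\kappa_\eta w$ and $h^\ep\to\ell_\eta w$ in $L^2(\Omega\times(0,1)^2)$. Their gradients
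$$\nabla z^\ep=\gamma_\eta(w^\ep)^2\,\nabla(u^\ep-v^\ep),\qquad\nabla h^\ep=\gamma_\eta(w^\ep)\,\nabla(u^\ep-v^\ep)$$
are bounded in the same space. Hence $\langle z^\ep\rangle\rightharpoonup\kappa_\eta w$ and $\langle h^\ep\rangle\rightharpoonup\ell_\eta w$ in $H^1(\Omega)$.

\noindent{\bf Step 1: The first inequality.}
It follows from $|\nabla\langle h^\ep\rangle|^2\le\langle|\nabla h^\ep|^2\rangle$ and weak lower semicontinuity.

\noindent{\bf Step 2: The limit of the twisted product.}
We test $-\dv(\sigma^\ep-\tau^\ep)=f$ with $\varphi z^\ep$ and average over $(\theta,\theta')$:
$$\int\varphi\,\langle(\sigma^\ep-\tau^\ep)\cdot\nabla z^\ep\rangle=f[\varphi\langle z^\ep\rangle]-\int\langle z^\ep(\sigma^\ep-\tau^\ep)\rangle\cdot\nabla\varphi.$$
The fluxes are bounded in $L^2$, and $z^\ep$ converges strongly to a function of $x$ alone. So the right side tends to
$$\kappa_\eta f[\varphi w]-\kappa_\eta\int w\,(\sigma-J)\cdot\nabla\varphi=\kappa_\eta\int\varphi\,(\sigma-J)\cdot\nabla w.$$
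The last equality is the equation $-\dv(\sigma-J)=f$ tested with $\varphi w$.

\noindent{\bf Step 3: The second inequality.}
Lemma \ref{point}, with $s=u^\ep/\ep$ and $s'=v^\ep/\ep$, gives
$$\frac\lam2|\nabla h^\ep|^2\le(\sigma^\ep-\tau^\ep)\cdot\nabla z^\ep+\frac1{2\lam}(1+|\nabla v^\ep|)^2.$$
We multiply by $\varphi$ and integrate. Step 2, Lemma \ref{resc} and \eqref{energy} complete the proof.\qed

\section{Building of the correctors}\label{seccor}

For $\nu\ge0$ and $p\in\R^N$ we consider
\begin{equation}\label{cellnu}
-D_p\cdot a(y,\theta+V,p+D_pV)-\nu\,\p_\theta^2V=0\quad\text{in }\T.
\end{equation}
Solutions are taken in $H^1(\T)$ if $\nu>0$. If $\nu=0$ they are taken in $\mathcal H_p$, and terms with the factor $\nu$ are omitted. As before, we write $\xi=p+D_pV$, $\tau=a(y,\theta+V,\xi)$ and $J=\int_\T\tau$. Testing with $V$ gives
\begin{equation}\label{energynu}
\int_\T\tau\cdot\xi+\nu\int_\T|\p_\theta V|^2=J\cdot p.
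\end{equation}
By \eqref{growth} it follows that, with $C=C(\lam,M)$,
\begin{equation}\label{boundnu}
\int_\T\big(|\xi|^2+\nu|\p_\theta V|^2\big)\le C(1+|p|)^2,\qquad J\cdot p\ge-\frac{M^2}{4\lam}.
\end{equation}
If $V$ is a solution, so is
\begin{equation}\label{shift}
V^c(y,\theta)=c+V(y,\theta+c),\qquad c\in\R,
\end{equation}
and it has the same mean flux.

\subsection{Monotonicity in the additional variable}

\begin{lem}[Ordering]\label{order}
Suppose that $\nu>0$, or that $\nu=0$ and $p\notin\Q^N$. Any two solutions $V,V'$ of \eqref{cellnu} satisfy either $V>V'$ almost everywhere or $V\le V'$ almost everywhere. Consequently there is at most one solution with zero mean, and it satisfies $\p_\theta V\ge-1$.
\end{lem}

\begin{proof}
Let $w=\min((V-V')^+,1/2)$, and test the difference of the two equations with $G_\eta(w)$. The derivatives of $w$ that occur vanish almost everywhere outside $\{0<V-V'<1/2\}$. By Lemma \ref{point} and \eqref{boundnu},
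$$\frac\lam2\int_\T|D_pH_\eta(w)|^2+\nu\int_\T|\p_\theta H_\eta(w)|^2\le C(1+|p|)^2.$$
Let $\chi$ be the indicator function of $\{V>V'\}$. By \eqref{stair}, $H_\eta(w)/\ell_\eta\to\chi/2$ boundedly. Dividing by $\ell_\eta^2$ and letting $\eta\to0$, we find $D_p\chi=0$ and $\nu\,\p_\theta\chi=0$.

So the Fourier coefficient of $\chi$ of index $(k,l)\in\Z^N\times\Z$ vanishes unless $k+lp=0$ and $\nu l=0$. Under our hypothesis this forces $(k,l)=0$. Hence $\chi$ is constant, which is the first assertion.

Two solutions with the same mean are therefore equal. For $c>0$, the solution $V^c$ has a larger mean than $V$, so $V^c>V$. This gives $\p_\theta V\ge-1$.
\end{proof}

For $\nu>0$, the form $\int_\T(|D_pV|^2+\nu|\p_\theta V|^2)$ is coercive on the functions of $H^1(\T)$ with zero mean. The fixed point argument of Proposition \ref{exist} then gives a solution of \eqref{cellnu} with zero mean. It is unique by Lemma \ref{order}. We denote it by $V_{\nu,p}$ and its mean flux by $J^\nu(p)$.

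\subsection{Compactness}

\begin{lem}[Stability]\label{compact}
Let $0<\nu_j\to\nu\ge0$ and $p_j\to p$. A subsequence of $V_j=V_{\nu_j,p_j}$ converges in $L^2(\T)$ to a solution $V$ of \eqref{cellnu} with zero mean. Along this subsequence, $J^{\nu_j}(p_j)$ converges to the mean flux of $V$.
\end{lem}

\begin{proof}
\noindent{\bf Step 1: Convergence of $V_j$.}
Let $\overline V_j(y)=\int_0^1V_j\,d\theta$. Since $\nabla\overline V_j=\int_0^1D_{p_j}V_j\,d\theta$, the sequence $\overline V_j$ is bounded in $H^1$. Periodicity and $\p_\theta V_j\ge-1$ give
$$\int_0^1|\p_\theta V_j|\,d\theta\le2,\qquad|V_j-\overline V_j|\le1.$$
Also, $\nabla_yV_j=D_{p_j}V_j-p_j\p_\theta V_j$ is bounded in $L^1$. Thus $V_j-\overline V_j$ is bounded in $W^{1,1}\cap L^\infty$, and a subsequence of $V_j$ converges in $L^2$ to some $V$.

\noindent{\bf Step 2: Convergence of the fluxes.}
By \eqref{boundnu} we may assume that $\xi_j\rightharpoonup\xi=p+D_pV$ and $\tau_j\rightharpoonup\tilde\tau$ in $L^2$. Moreover $V\in H^1(\T)$ if $\nu>0$, and
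$$-D_p\cdot\tilde\tau-\nu\,\p_\theta^2V=0.$$
Testing this equation with $V$ shows that \eqref{energynu} holds with $\tilde\tau$ in place of $\tau$ and $J=\int_\T\tilde\tau$. We compare it with \eqref{energynu} for $V_j$ and use lower semicontinuity of the term in $\nu$. This gives
$$\limsup_j\int_\T\tau_j\cdot\xi_j\le\int_\T\tilde\tau\cdot\xi.$$
Since $a(y,\theta+V_j,\xi)$ converges strongly in $L^2$, (H2) yields
$$\lam\limsup_j\int_\T|\xi_j-\xi|^2\le\limsup_j\int_\T\big(\tau_j-a(y,\theta+V_j,\xi)\big)\cdot(\xi_j-\xi)\le0.$$
Hence $\xi_j\to\xi$ in $L^2$, and $\tilde\tau=a(y,\theta+V,\xi)$.
\end{proof}

\subsection{Proof of Theorem \ref{thmcell}}\mbox{}

\noindent{\bf Step 1: Existence and irrational slopes.}
Lemma \ref{compact}, with $p_j=p$ and $\nu_j\to0$, gives a corrector of slope $p$. So $\ab(p)$ is nonempty, and it is bounded by \eqref{energy}. By \eqref{shift}, any corrector can be normalized to have zero mean without changing its mean flux. Assertion (iii) then follows from Lemma \ref{order}.

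\noindent{\bf Step 2: Strict monotonicity.}
Let $J\in\ab(p)$ and $K\in\ab(q)$. Lemma \ref{resc} provides an admissible family with limit $(q\cdot x,K)$. By Lemma \ref{twist},
\begin{equation}\label{strict}
\kappa_\eta\,(K-J)\cdot(q-p)\ge\frac\lam2\ell_\eta^2|q-p|^2-C_1(1+|p|)^2\quad\text{for all }\eta>0.
\end{equation}
If $q\neq p$, the right side is positive for small $\eta$.

If $\omega(t)=Lt$, then $\ell_\eta=\frac2L\log(1+\frac L{2\eta})$ takes every positive value, and
$$\kappa_\eta\le\ell_\eta^2\,\frac{\max\gamma_\eta}{\min\gamma_\eta}=\ell_\eta^2\,e^{L\ell_\eta/2}.$$
We choose $\eta$ so that $\ell_\eta|q-p|=2\sqrt{C_1/\lam}\,(1+|p|)$. The right side of \eqref{strict} is then $\frac\lam4\ell_\eta^2|q-p|^2$, and \eqref{modulus} follows. This proves (ii).

\noindent{\bf Step 3: Maximality.}
For $\nu>0$, the map $J^\nu$ is continuous, by Lemma \ref{compact} and uniqueness. Fix $b\in\R^N$. By \eqref{boundnu},
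$$(p+J^\nu(p)-b)\cdot p>0\quad\text{for }|p|=R,$$
where $R$ is large and independent of $\nu$. Brouwer's theorem gives $p^\nu\in B_R$ with $p^\nu+J^\nu(p^\nu)=b$. Letting $\nu\to0$ along a subsequence, Lemma \ref{compact} gives $p$ and $J\in\ab(p)$ with $p+J=b$.

Now suppose that a pair $(q,K)$ satisfies $(K-J)\cdot(q-p)\ge0$ for all $(p,J)$ in the graph of $\ab$. Choosing $(p,J)$ in the graph with $p+J=q+K$, we obtain $-|q-p|^2\ge0$. Thus $(q,K)=(p,J)$, and $\ab$ is maximal. In particular, each $\ab(q)$ is an intersection of closed half-spaces. This proves (i).

\noindent{\bf Step 4: Rational slopes.}
Let $np\in\Z^N$. For any corrector, the functions $U_\theta-p\cdot y$ given by \eqref{leaf} are $n\Z^N$-periodic. The mean flux of the corrector is the average over $\theta\in(0,1)$ of the mean values of $a(y,U_\theta,\nabla U_\theta)$. It therefore belongs to the convex hull in (iv).

Conversely, let $W$ be as in (iv), and let $J$ be the mean value of $a(y,W,\nabla W)$. Then $\ep W(x/\ep)$ is admissible with limit $(p\cdot x,J)$. Step 2 of Subsection \ref{proofconv}, which uses only (i), gives $J\in\ab(p)$. Since $\ab(p)$ is convex, (iv) follows.\qed

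\section{The two-scale limit}\label{sectwo}

We prove Theorem \ref{thmtwo}. Write $f=\dv F$ with $F\in L^2(\Omega)^N$. Along a subsequence, the fluxes converge weakly to some $\sigma$, and $\Phi(x/\ep,u^\ep/\ep,\nabla u^\ep)$ converges weakly-$*$ to some $\Phi^0$. Let $x_0\in\Omega_*$ be an $L^2$-Lebesgue point of $\Phi^0$, $\sigma$, $\nabla u^0$ and $F$. Set $p=\nabla u^0(x_0)$, and define $U_\theta$ from $V_p$ by \eqref{leaf}. By Theorem \ref{thmcell}(iii), we may choose a version of $U_\theta$ that is nondecreasing in $\theta$. It suffices to prove
\begin{equation}\label{goal}
\Phi^0(x_0)=\int_0^1\int_Q\Phi(y,U_\theta,\nabla U_\theta)\,dy\,d\theta.
\end{equation}

\noindent{\bf Step 1: Blow-up at a random cell.}
For small $r>0$, choose $k$ uniformly at random in $\{k\in\Z^N:\ep k\in B_r(x_0)\}$. Extending $u^\ep$ and $F$ by zero, set
$$W_{r,\ep}(y)=\frac{u^\ep(\ep k+\ep y)}\ep-m,\qquad F_{r,\ep}(y)=F(\ep k+\ep y)-F(x_0),$$
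where $m\in\Z$ is such that $\int_QW_{r,\ep}\in[0,1)$. Fix $R$. For small $\ep$, the balls $\ep k+\ep B_R$ lie in $B_{2r}(x_0)$, and their overlap is bounded in terms of $R$ and $N$.

We apply the second inequality of \eqref{main}, with $0\le\varphi\le1$ equal to $1$ on $B_{2r}(x_0)$ and supported in $B_{3r}(x_0)$. By the choice of $x_0$, the term containing $\kappa_\eta$ is $o(r^N)$ for fixed $\eta$. By \eqref{equiv}, the shifts by $k$ and $m$ disappear after integration in $\theta$. We obtain
$$\limsup_{r\to0}\limsup_{\ep\to0}\E\int_0^1\int_{B_R}|\nabla H_\eta(W_{r,\ep}-U_\theta)|^2\,dy\,d\theta\le C_R,$$
where $C_R$ does not depend on $\eta$.

A diagonal argument gives sequences $r_j\to0$ and $\ep_j$, with $\ep_j/r_j\to0$, such that $W_j=W_{r_j,\ep_j}$ and $F_j=F_{r_j,\ep_j}$ satisfy
\begin{gather}
\limsup_j\E\int_0^1\int_{B_R}|\nabla H_\eta(W_j-U_\theta)|^2\le C_R,\label{noncross}\\
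\E\int_{B_R}|F_j|^2\to0,\qquad\E\int_Q\Phi(y,W_j,\nabla W_j)\to\Phi^0(x_0),\notag
\end{gather}
whenever $R$ and $1/\eta$ are positive integers.

Taking $\eta=1$ bounds $\E\int_{B_R}|\nabla W_j|^2$ for large $j$. By Poincar\'e's inequality, the laws of $W_j$ are tight in $L^2_{loc}(\R^N)$. By the theorems of Prokhorov and Skorokhod, we may assume that $(W_j,F_j)\to(W,0)$ almost surely in $L^2_{loc}$. Fatou's lemma gives $\E\int_{B_R}|\nabla W|^2<\infty$.

For fixed $k\in\Z^N$, the laws of $W_j$ and $W_j(\cdot+k)$, taken modulo integer constants, differ by $O(\ep_j/r_j)$ in total variation. Hence $W$ and $W(\cdot+k)$ have the same law modulo integer constants.

\noindent{\bf Step 2: Convergence of the gradients.}
Let $T_j$ be the truncation of $W_j-W$ at the levels $\pm1$. In $L^2$ of the product of the probability space with any ball, $T_j\to0$ strongly and $\nabla T_j\rightharpoonup0$ weakly. For $0\le\zeta\in C_c^\infty(\R^N)$, (H2) gives
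$$\lam\,\E\int\zeta|\nabla T_j|^2\le\E\int\zeta\,a(y,W_j,\nabla W_j)\cdot\nabla T_j-\E\int\zeta\,a(y,W_j,\nabla W)\cdot\nabla T_j.$$
Testing the equation $\dv(a(y,W_j,\nabla W_j)+F_j)=0$ with $\zeta T_j$ shows that the first term on the right tends to $0$. The second tends to $0$ because $a(y,W_j,\nabla W)$ converges strongly. Hence $\nabla W_j\to\nabla W$ locally in measure, and
\begin{equation}\label{phiW}
\Phi^0(x_0)=\E\int_Q\Phi(y,W,\nabla W).
\end{equation}
By Fatou's lemma, the bound \eqref{noncross} also holds for $W$.

\noindent{\bf Step 3: Identification of $W$.}
We divide this bound by $\ell_\eta^2$ and let $\eta\to0$. By \eqref{affine} and \eqref{stair}, almost surely $S(W-U_\theta)$ is constant in $y$ for almost every $\theta\in(0,1)$. The same then holds for almost every $\theta\in\R$. Since $S(t)$ has the sign of $t$, the function $W-U_\theta$ has a constant sign.

Let $\theta^*=\sup\{\theta:\int_QU_\theta<\int_QW\}$. Then
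$$U_\theta<W\ \text{ for a.e. }\theta<\theta^*,\qquad U_\theta\ge W\ \text{ for a.e. }\theta>\theta^*,$$
and these properties characterize $\theta^*$. By \eqref{equiv}, replacing $W$ by $W(\cdot+k)+m$ changes $\theta^*$ into $\theta^*+p\cdot k+m$. Since $p\notin\Q^N$, Step 1 shows that the law of $\theta^*$ modulo $1$ is invariant under an irrational rotation. It is therefore uniform.

The monotone map $\theta\mapsto U_\theta\in L^1_{loc}$ has at most countably many discontinuities, and $\theta^*$ avoids them almost surely. Thus $W=U_{\theta^*}$, and \eqref{phiW} becomes \eqref{goal}.\qed

\section{Appendix}

\noindent{\bf Proof of Proposition \ref{generic}.}
By Theorem \ref{thmcell}(iii), $\ab$ is single-valued outside $\Q^N$. By \eqref{energy}, $\ab(0)=\{0\}$. Fix $p\neq0$ with $np\in\Z^N$. By Baire's theorem, it suffices to find an open dense set of coefficients for which $\ab(p)$ has more than one point.

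\noindent{\bf Step 1: A smooth foliation.}
For each $c\in\R$ there is exactly one entire solution $W_c$ such that $W_c-p\cdot y$ is $n\Z^N$-periodic with mean $c$. Indeed, the proofs of Proposition \ref{exist} and Lemma \ref{order} apply on $\R^N/n\Z^N$, with $\nabla$ in place of $D_p$. By the De Giorgi and Schauder estimates, $W_c$ is smooth.

The linearized operator is
$$\mathcal Lw=\dv\big(A(y,W_c)\nabla w+\p_sA(y,W_c)\nabla W_c\,w\big).$$
Its adjoint has no term of order zero. By the maximum principle and the Fredholm alternative, the range of $\mathcal L$ on the torus consists of the functions with zero mean, and its kernel is spanned by a positive function, the invariant density. So $\mathcal L$ is an isomorphism from $C^{l+2,\alpha}$ to $C^{l,\alpha}$ on functions with zero mean, for every $l\ge0$ and $0<\alpha<1$.

By the implicit function theorem, $W_c(y)$ is smooth in $(y,c)$ and depends continuously on $A$. The function $\p_cW_c$ lies in the kernel of $\mathcal L$ and has mean $1$, so it is positive. Uniqueness gives
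$$W_c(y+k)+m=W_{c+p\cdot k+m}(y)\quad\text{for }k\in\Z^N,\ m\in\Z.$$
Therefore $c\mapsto W_c(y)$ has a smooth inverse $s\mapsto\Theta(y,s)$, and $\cos(2\pi n\Theta)$ is $\Z^{N+1}$-periodic.

\noindent{\bf Step 2: Perturbation.}
Let $J_A(c)$ be the mean value of $A(y,W_c)\nabla W_c$. By Step 1, the set of coefficients $A$ for which $J_A$ is not constant is open. By Theorem \ref{thmcell}(iv), $\ab(p)$ has more than one point for such $A$.

To prove density, suppose that $J_A\equiv J$. Then $J\ne0$, because $J\cdot p$ is the mean value of $A(y,W_c)|\nabla W_c|^2$. For $0<t<1$ set
$$A_t=\big(1+t\cos(2\pi n\Theta)\big)A.$$
The new factor is constant on the graph of each $W_c$. So $W_c$ is also a solution for $A_t$, and
$$J_{A_t}(c)=\big(1+t\cos(2\pi nc)\big)J$$
is not constant. Since $A_t\to A$ in $C^\infty(\T)$ as $t\to0$, the proof is complete.\qed

\end{document}
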